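# On the deformation of maps to branched coverings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a map between closed oriented smooth $n$-manifolds which is surjective on fundamental groups is homotopic to a branched covering as soon as its degree exceeds a constant depending only on $n$. Edmonds proved such a theorem in dimension three in 1979. From a relative version we deduce that a closed, simply connected, formal $n$-manifold is quasiregularly elliptic if and only if its real cohomology algebra embeds in the exterior algebra of $\mathbf R^n$. For these manifolds, this answers Gromov's question whether ellipticity and quasiregular ellipticity are equivalent.

---

Let $M$ and $N$ be connected oriented PL manifolds of dimension $n$. A PL map $f\colon M\to N$ is *positive* if $M$ has a triangulation such that:

- $f$ is injective on every simplex;
- $f$ preserves the orientation of every $n$-simplex.

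Between closed manifolds, the positive maps are exactly the orientation-preserving *branched coverings*: they have finite fibers and are ordinary coverings outside a polyhedron of codimension two. Smooth manifolds will be given the PL structure of a smooth triangulation.

Alexander [Al] showed in 1920 that every closed oriented manifold is a branched covering of the sphere. For other targets, one has to ask which homotopy classes contain a branched covering. In dimension three, Edmonds [Ed] proved that every $\pi_1$-surjective map of degree at least three can be deformed to one. The question in higher dimensions is raised, for instance, in [Si] and [PS]. In dimension four, branched coverings onto particular targets were constructed by Rickman [Ri] and by Piergallini and Zuddas [PZ]; see also the recent preprint [Br]. Our main result holds for every target and controls the homotopy class.

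**Theorem 1.** *For every $n\ge4$ there is an integer $d(n)$ with the following property. Any $\pi_1$-surjective map of degree at least $d(n)$ between closed connected oriented smooth $n$-manifolds is homotopic to a branched covering.*

The constant must grow with $n$, since a branched covering $T^n\to S^n$ has degree at least $n$ (Berstein and Edmonds [BE]). We do not determine its best value. If a map of positive degree is not $\pi_1$-surjective, the theorem can be applied to its lift to the finite cover determined by the image of $\pi_1$, provided this lift has degree at least $d(n)$. Precomposing with self-coverings of the torus, we obtain:

**Corollary 2.** *Let $N$ be a closed simply connected smooth $n$-manifold, $n\geq4$. If there is a map $T^n\to N$ of non-zero degree, then there is a branched covering $T^n\to N$.*

This contradicts the assertion in [PS] that $T^4$ is not a branched covering of $\#^3(S^2\times S^2)$, as do the coverings already constructed in [PZ]. The proof of Proposition 3.1 in the arXiv version of [PS] passes from the invariance of a cup product on a polyhedron $X$ to the invariance of the corresponding exterior product. This step is not justified, because $\Lambda^rH^1(X)\to H^r(X)$ need not be injective.

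Much of the interest in branched coverings by tori comes from analysis. Let $N$ be a closed oriented Riemannian $n$-manifold, and write $J_F$ for the Jacobian of a map $F\colon\mathbf R^n\to N$. The manifold $N$ is:

- *quasiregularly elliptic* if there is a non-constant continuous $F\in W^{1,n}_{\rm loc}$ with $|DF|^n\le KJ_F$ almost everywhere, for some $K$;
- *elliptic* if there is a Lipschitz $F$ with $\limsup_{r\to\infty}r^{-n}\int_{|x|\le r}J_F>0$.

Gromov asked which simply connected manifolds are quasiregularly elliptic, and whether the two notions agree [Gr1, Gr2]; see also Manin and Prywes [MP]. After work of Bonk and Heinonen [BH] and Prywes [Pr], Heikkilä and Pankka [HP] proved that the real cohomology of a quasiregularly elliptic manifold embeds in $\Lambda^*\mathbf R^n$. Together with [PZ], this settled the simply connected case in dimension four. We prove the converse of their theorem in all dimensions, for simply connected manifolds that are formal in the sense of rational homotopy theory.

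**Theorem 3.** *For a closed, simply connected, formal Riemannian manifold $N$ of dimension $n\ge4$, the following are equivalent:*

1. *$N$ is quasiregularly elliptic;*
2. *$N$ is elliptic;*
3. *the graded algebra $H^*(N;\mathbf R)$ embeds in $\Lambda^*\mathbf R^n$;*
4. *there is a Lipschitz map $\mathbf R^n\to N$ whose Jacobian is almost everywhere greater than a positive constant.*

The equivalence of (2) and (3) is due to Berdnikov, Guth and Manin [BGM]. What is new is that these conditions imply (4), and hence (1). Formality holds for all simply connected closed manifolds of dimension at most six [Mi] and for all closed Kähler manifolds [DGMS]. We do not settle Gromov's question without the hypotheses of formality and simple connectivity. Here are some explicit cases.

**Corollary 4.** *A closed simply connected five-manifold is quasiregularly elliptic if and only if its second Betti number is at most four. For $m\ge2$, the connected sum of $k$ copies of $S^m\times S^m$ is quasiregularly elliptic if and only if $2k\le\binom{2m}{m}$. Every compact simply connected symmetric space is quasiregularly elliptic.*

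The plan of the proof resembles that of Giroux and Goodman [GG]. To connect two open books, they first stabilize them into a flexible class, where only homotopy data matter, and then reach the desired object by destabilizing. We work with maps, without using contact geometry. A stabilization now adds summands $S^1\times S^{n-1}$ to the source. We show that a map of large degree has a positive stabilization (Section 2). We also show that, after further stabilizations which preserve positivity, all the added summands can be removed while the map stays positive (Section 1).

Three classical devices are involved: Alexander's replacement of a negative simplex by its outside [Al], the use of grids in general position as in Ostrand [Os], and Montesinos' surgery on symmetric circles [Mo]. For Theorem 3 we apply the construction cube by cube to a Lipschitz map provided by Manin's shadowing principle [Ma].

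## 1 Stabilization

From now on $n\ge4$. We denote by $N$ a closed connected oriented PL $n$-manifold, and by $W$ a compact connected oriented PL $n$-manifold, possibly with boundary. Standard facts of PL topology are taken from [RS]. A *regular point* of a map $W\to N$ is a point of $\operatorname{Int}W$ at which the map is a local homeomorphism.

**Definition 5.** Let $T$ be an oriented manifold obtained from $W\times[0,1]$ by attaching one-handles to $\operatorname{Int}W\times\{1\}$, and let $W'$ be its upper boundary. A map $f'\colon W'\to N$ is a *stabilization* of $f\colon W\to N$ if there is a map $T\to N$ which equals $f$ on $W\times\{0\}$, equals $f'$ on $W'$, and is constant on each segment $\{x\}\times[0,1]$ with $x\in\partial W$.

A homotopy relative to $\partial W$ gives a stabilization, and a stabilization of a stabilization is again one. We will repeatedly use the following remark. If a surgery changes a map only over a ball in $N$, then the old and new maps extend over the trace of the surgery, because the ball is contractible.

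**Example 6** (Bridges). Let $f$ be positive, and let $D\subset N$ be a ball with two disjoint lifts $D_1,D_2$ consisting of regular points. Take a flat $(n-1)$-disk $E\subset\operatorname{Int}D$. Cut $D_1$ and $D_2$ along the lifts of $E$ and glue them crosswise. This replaces $D_1\sqcup D_2$ by the double cover of $D$ branched along the unknotted sphere $\partial E$, which is $S^{n-1}\times[0,1]$. The result is a positive stabilization of $f$. We say that it is obtained by building a *bridge* between $D_1$ and $D_2$.

A second kind of stabilization removes the part of the source where the orientation is reversed.

**Lemma 7.** *Let $f\colon W\to N$ be a PL map with finite fibers. Let $c_1,\dots,c_r\subset W$ be PL $n$-balls with disjoint interiors. Assume that $f$ is an orientation-reversing embedding on each $c_i$ and preserves orientation outside their union. Assume also that there are balls $c_i'\subset\operatorname{Int}W$, disjoint from each other and from all the $c_j$, such that $f$ maps $c_i'$ homeomorphically onto $f(c_i)$.*

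*Then $f$ has a positive stabilization. The regular points of $f$ lying outside all the $c_i$ and $c_i'$ survive as regular points with the same images.*

We call $c_i'$ the *twin* of $c_i$. The balls $c_i$ are allowed to touch each other and $\partial W$.

*Proof.* Choose a ball $b_i\subset\operatorname{Int}c_i$ and a product structure on $c_i\setminus\operatorname{Int}b_i$. This structure identifies $\partial b_i$ with $\partial c_i$, which $f$ identifies with $\partial c_i'$. Extend the composite to a homeomorphism $b_i\to c_i'$. It reverses orientation, so we can use it to attach an orientable one-handle.

In the upper boundary $W'$, the two balls $c_i$ and $c_i'$ are replaced by a cylinder $A_i=\partial c_i\times[0,1]$. Each segment of this cylinder joins a point of $\partial c_i$ to the point of $\partial c_i'$ with the same image.

Choose thin disjoint collars $C_i=\partial c_i'\times[1,2]$ on the outside of the twins, missing $\partial W$ and all the $c_j$. Define $f'$ on $A_i\cup C_i=\partial c_i'\times[0,2]$ by compressing $[0,2]$ affinely onto $[1,2]$ and then applying $f$. Set $f'=f$ elsewhere. This map is continuous. It is positive because $f$ is positive on the collars and on all the remaining $n$-simplices.

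Finally, $f'$ is homotopic relative to the boundary to the extension of $f$ that is constant along the segments of each $A_i$. That extension sends $A_i$ into the ball $f(c_i)$, so it is a stabilization of $f$. ∎

The main point of this section is that stabilizations can be undone.

**Proposition 8.** *Let $f\colon W\to N$ be $\pi_1$-surjective. Suppose that $f$ has a positive stabilization for which every point of $N$ has at least four regular preimages. Then $f$ is homotopic relative to $\partial W$ to a positive map.*

We will cancel the one-handles with two-handles of a special form. Let $g\colon X\to N$ be a positive map containing a bridge with disk $E$. Let $\alpha\subset N$ be an embedded arc which meets $\partial E$ exactly at its ends, and is transverse to a face of $\partial E$ there. Suppose that $\alpha$ has two lifts whose interiors are disjoint and consist of regular points, and whose ends lie on the ramification sphere of the bridge. The union of these lifts is a circle, which we call *symmetric*.

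**Lemma 9** (after Montesinos [Mo]). *Given symmetric circles over disjoint arcs, one can attach two-handles to $X\times[0,1]$ along their copies in $X\times\{1\}$, and extend $g$ over these handles so that it is positive on the new upper boundary.*

*Proof.* It suffices to treat one circle $\lambda$. A thin regular neighborhood $D$ of its arc can be written as $D^2\times D^{n-2}$, with $D\cap\partial E=\{\text{two points}\}\times D^{n-2}$. The component of $g^{-1}(D)$ containing $\lambda$ is the double cover of $D$ branched along these two disks. It can therefore be identified with $\partial D^2\times D^{n-1}$ in such a way that the deck transformation is the restriction of the involution
$$\iota(x_1,x_2;z_1,z_2,\dots,z_{n-1})=(x_1,-x_2;-z_1,z_2,\dots,z_{n-1})$$
of $D^2\times D^{n-1}$. Here all disks are taken to be cubes. Attach the handle $D^2\times D^{n-1}$ by this identification.

The quotient of the handle by $\iota$ is an $(n+1)$-ball. Its boundary is the union of the ball $D$ and of $D^*=(D^2\times\partial D^{n-1})/\iota$. Hence $D^*$ is a ball, and the identity of $\partial D^*=\partial D$ extends to a PL homeomorphism $D^*\to D$. The composite $D^2\times\partial D^{n-1}\to D^*\to D$ is the required positive map. It extends over the handle because $D$ is contractible. ∎

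*Proof of Proposition 8.* Let $f'\colon W'\to N$ be the given stabilization, and choose triangulations making it simplicial. Denote by $\Gamma_N$ the dual graph of $N$. Define a graph $\Gamma$ whose vertices are the $n$-simplices of $W'$, identified with their barycenters, and which has:

- a *horizontal* edge for each $(n-1)$-simplex not contained in $\partial W'$;
- a *vertical* edge $uv$ for each pair of distinct $n$-simplices $u,v$ with the same image.

Since $f'$ is positive, it induces a map $\Gamma\to\Gamma_N$ which sends horizontal edges to edges and collapses vertical edges. By hypothesis, there are at least four vertices over each vertex of $\Gamma_N$, and at least four horizontal edges over each edge.

For every vertical edge $uv$, build a bridge between $u$ and $v$. Use disjoint small balls $D_{uv}$, each inside the simplex $f'(u)$ and away from the dual two-skeleton of $N$. We obtain a positive stabilization $g\colon X\to N$ of $f$.

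In the interior of $f'(u)$, choose a loop $\ell_{uv}$ based at the barycenter which crosses the disk $E_{uv}$ once and avoids the other small balls. Its lift starting at $u$ runs once through the bridge and ends at $v$; we use this lift to represent the edge $uv$ in $X$. Its lift starting at any third simplex is a null-homotopic loop. In this way we get a $\pi_1$-surjective map $\Gamma\to X$.

*The kernel of $g_*$.* A *triangle* in $\Gamma$ is a loop of three vertical edges. A *square* is a loop made of two horizontal edges over the same edge of $\Gamma_N$ and the two vertical edges joining their ends.

Attach two-cells to $\Gamma$ along all triangles and squares. The resulting complex maps to $\Gamma_N$ with simply connected fibers over the vertices, and with non-empty connected fibers over the open edges, above which it is a product. By van Kampen's theorem, its fundamental group is $\pi_1\Gamma_N$.

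Now $\pi_1N$ is the quotient of $\pi_1\Gamma_N$ by the boundaries of the dual two-cells. Each dual two-cell lifts to $X$, since its center has a regular preimage under $f'$. Therefore the kernel of $g_*\colon\pi_1X\to\pi_1N$ is normally generated by the triangles and squares.

*Double paths.* A *double path* is an ordered pair of paths of regular points of $X$ which have the same projection and are distinct at every time. Starting from two vertices of $\Gamma$ in the same fiber, we have two elementary double paths:

- both points follow horizontal edges over the same edge of $\Gamma_N$;
- one point follows a vertical edge $uv$, while the other, located at a third vertex, follows the null-homotopic lift of $\ell_{uv}$.

With these moves, the first point can follow any edge path in $\Gamma$, up to homotopy. Indeed, before a vertical step we move the second point, if necessary, to a vertex not on that edge. Before a horizontal step we move it to the origin of another horizontal edge with the same projection.

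Moreover, the first point can go around a triangle or a square while the second describes a null-homotopic loop. For a triangle, move the second point to a fourth vertex, leave it there, and bring it back by the reverse move at the end. For a square, move it to the origin of a third horizontal edge, let it go out and back along this edge, and again bring it back by the reverse move.

Fix two vertices $u\ne u'$ in one fiber. Taking conjugates, inverses and products of these double loops, we conclude:

$(*)$ *For every $a\in\ker g_*\subset\pi_1(X,u)$, there is a double loop based at $(u,u')$ whose first component represents $a$ and whose second component is null-homotopic.*

*Symmetric circles.* Let $\gamma$ be the projection of such a double loop. Choose an arc $\beta$ in $f'(u)$ from $\partial E_{uu'}$ to the barycenter, otherwise missing $E_{uu'}$ and the other small balls. Two lifts of $\beta$ start at the same ramification point and end at $u$ and $u'$. Hence $\beta\gamma\beta^{-1}$ has two lifts which together form a loop freely homotopic to $a$.

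A small perturbation, with the ends sliding in $\partial E_{uu'}$, turns $\beta\gamma\beta^{-1}$ into an embedded arc meeting $\partial E_{uu'}$ only at its ends. The two lifts persist, because they consist of regular points away from their ends. Thus every element of $\ker g_*$ is freely homotopic to a symmetric circle. By general position, finitely many elements can be represented over disjoint arcs.

*Cancellation.* Let $T$ be the cobordism from $W$ to $X$, and let $\Sigma_1,\dots,\Sigma_s\subset X$ be the belt spheres of all its one-handles, including the bridges. The complement of these spheres is $W$ with finitely many points removed. It is connected, and its fundamental group maps onto $\pi_1N$. So there are disjoint circles $\mu_1,\dots,\mu_s\subset\operatorname{Int}X$ such that $\mu_i$ crosses $\Sigma_i$ once, misses the other spheres, and has null-homotopic image in $N$.

Choose symmetric circles $\lambda_i$ homotopic to the $\mu_i$ and lying over disjoint arcs. Attach two-handles along them as in Lemma 9. Since $n\ge4$, the links $\bigcup\lambda_i$ and $\bigcup\mu_i$ are ambient isotopic in $\operatorname{Int}X$. The two-handles therefore cancel the one-handles, whatever their framings.

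The resulting cobordism is thus PL homeomorphic to $W\times[0,1]$, relative to $W\times\{0\}\cup\partial W\times[0,1]$. Its map to $N$ is a homotopy relative to $\partial W$ from $f$ to a positive map. ∎

## 2 Tilings

To apply Lemma 7 we must find twins. The number of negative sheets over a point may be arbitrarily large compared with the degree, but each of them is compensated by an extra positive sheet. Only the losses along the boundaries of the balls need to be bounded.

**Definition 10.** A *tiling* for a PL map $f$ between $n$-manifolds is a locally finite covering of the source by PL $n$-balls with disjoint interiors, called *tiles*, on each of which $f$ is injective. It has *multiplicity at most $v$* if every point belongs to at most $v$ tiles.

A tile is *positive* or *negative* according to whether $f$ preserves or reverses its orientation. We say that $f\colon W\to N$ has *degree at least $d$* if $\deg(f,y)\ge d$ for every $y\in N\setminus f(\partial W)$. This condition is invariant under homotopy relative to $\partial W$.

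**Proposition 11.** *Suppose that $f\colon W\to N$ has a tiling of multiplicity at most $v$ in which at most $b$ tiles meet $\partial W$. If $f$ has degree at least $4^n(v+b)$, then it has a positive stabilization for which every point of $N$ has at least four regular preimages.*

We first spread out the images of the boundaries of the tiles.

**Lemma 12.** *After a homotopy relative to $\partial W$, and with the same tiling, every point $y\in N$ lies in $f(\partial\sigma)$ for at most $nv+b$ tiles $\sigma$.*

*Proof.* Fix metrics on $W$ and $N$. Choose $\delta>0$ so that a set of diameter less than $\delta$ meets at most $v$ tiles and, if it meets $\partial W$, meets only tiles that touch $\partial W$. Since $W$ is compact and $f$ has finite fibers, there is $\varepsilon>0$ such that the preimage of any set of diameter less than $3\varepsilon$ has components of diameter less than $\delta$.

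Cover $N$ by the interiors of finitely many PL balls of diameter less than $\varepsilon$. We modify $f$ over these balls in turn, always staying $\varepsilon$-close to the original map. At every stage, the components of the preimage of each ball then have diameter less than $\delta$.

Identify the current ball $B$ with $[-1,1]^n$, and put $\varphi(x)=1-|x|_\infty$. For small $p\in\mathbf R^n$, the formula
$$h_p(x)=x+\varphi(x)\,p$$
defines a PL homeomorphism of $B$ which fixes $\partial B$. Let $C_1,\dots,C_s$ be the components of $f^{-1}(B)$ that miss $\partial W$, and replace $f$ on $C_i$ by $h_{p_i}\circ f$. This is a homotopy relative to $\partial W$.

If the $p_i$ are small, the new map is still injective on each tile. Indeed, the intersections of a tile with the different components of $f^{-1}(B)$ have disjoint compact images.

Let $Z_i\subset B$ be the image, before this change, of $C_i\cap\bigcup_\sigma\partial\sigma$. It is a compact polyhedron of dimension less than $n$. A given point $y\in\operatorname{Int}B$ belongs to $h_p(Z_i)$ only if $p=(y-x)/\varphi(x)$ for some $x\in Z_i\cap\operatorname{Int}B$. These values of $p$ form a set of measure zero.

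We may therefore choose the $p_i$ successively as follows. For $j\ge0$, let $Y_j$ be the polyhedron of points of $\operatorname{Int}B$ lying in at least $j$ of the sets $h_{p_1}(Z_1),\dots,h_{p_{i-1}}(Z_{i-1})$. Choose $p_i$ so that $h_{p_i}(Z_i)$ misses a countable dense subset of each $Y_j$. Its intersection with $Y_j$ is then nowhere dense in $Y_j$, and so has smaller dimension. By induction, $\dim Y_j\le n-j$ at every stage.

Consequently a point $y\in\operatorname{Int}B$ lies in at most $n$ of the sets $h_{p_i}(Z_i)$. Each $C_i$ meets at most $v$ tiles, and the remaining components together meet at most $b$. This gives the required bound over $\operatorname{Int}B$. Since the fibers over all other points are unchanged, the bound holds everywhere once all the balls have been treated. ∎

*Proof of Proposition 11.* Apply Lemma 12 and set $k=nv+b$. For $n\ge4$ we have $n2^{n+1}+n+3^n\le4^n$, and hence
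$$d:=4^n(v+b)\ \ge\ k+2^n(k+n)+3^n .$$

Let $P$ be the union of the interiors of the positive tiles. It is an open set of regular points, disjoint from the negative tiles. For $y\in N$, let $p(y)$ and $q(y)$ be the numbers of positive and negative tiles $\sigma$ with $y\in f(\operatorname{Int}\sigma)$. Take a point $y'$ close to $y$ and outside all the $f(\partial\sigma)$. Then $p(y')\le p(y)+k$, $q(y')\ge q(y)$ and $p(y')-q(y')\ge d$. Thus
$$p(y)\ \ge\ q(y)+2^n(k+n)+3^n\qquad\text{for all }y\in N. \tag{1}$$

Number the negative tiles $\sigma_1,\dots,\sigma_m$ and identify each of them with a cube. We cut them successively into boxes, using finitely many hyperplanes parallel to their faces. Let $H_j\subset N$ denote the image of the part of these hyperplanes lying in $\operatorname{Int}\sigma_j$. We require two properties after step $j$:

- for each $i$, the points lying in at least $i$ of $H_1,\dots,H_j$ are contained in a compact polyhedron of dimension at most $n-i$;
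- all boxes of $\sigma_1,\dots,\sigma_j$ have been given pairwise disjoint twins in $P$.

Assume that these hold for some $j\ge0$, and count the boxes whose image contains a given point $y$. Every tile contributes at most $2^n$ boxes. There are at most $k$ tiles with $y\in f(\partial\sigma_i)$, and at most $n$ with $y\in H_i$. Any other tile whose image contains $y$ contributes exactly one box. So at most $q(y)+2^n(k+n)$ preimages of $y$ lie in twins. Let $P_j$ be the complement of the twins in $P$. It is open, and by (1),
$$\#\bigl(f^{-1}(y)\cap P_j\bigr)\ge3^n\qquad\text{for all }y\in N. \tag{2}$$

By compactness of $N$, every sufficiently small subset of $N$ now has $3^n$ disjoint lifts to $P_j$. Cut $\sigma_{j+1}$ so finely that this applies to the image of every box. To keep the first property, pull the polyhedra occurring in it back to $\sigma_{j+1}$, triangulate them, and take hyperplanes through none of their vertices.

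Now choose twins for the new boxes one at a time. A box $c$ meets at most $3^n-1$ other boxes $e$ of $\sigma_{j+1}$. For each of them, $f(c)\cap f(e)=f(c\cap e)$ is connected, and two lifts of a connected set to $P$ are equal or disjoint. Hence a twin already chosen for $e$ meets at most one of the $3^n$ available lifts of $f(c)$. At least one lift remains, and we take it as the twin of $c$. This completes the induction.

After step $m$, Lemma 7 applies to the family of all boxes. By (2) with $j=m$, every point of $N$ keeps at least $3^n\geq4$ regular preimages. ∎

It remains to produce tilings of bounded multiplicity. The *valence* of a triangulated $n$-manifold is the largest number of $n$-simplices containing a vertex. The next argument, by finiteness of local models, is of a kind familiar in quantitative topology.

**Lemma 13.** *Given $n$ and $v_0$, there is an integer $v$ with the following property. Let $K$ and $L$ be combinatorial $n$-manifolds without boundary, of valence at most $v_0$ and with ordered vertices. Any simplicial map $f_0\colon K\to L$ is PL homotopic to a map having a tiling of multiplicity at most $v$, each tile of which lies in a simplex of $K$.*

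*Moreover, the homotopy and the tiles on an ordered simplex $\sigma$ depend only on the map $f_0|_\sigma$.*

*Proof.* For a simplex $\tau$ of $L$, let $S(\tau)$ be the subcomplex generated by the simplices meeting $\tau$. Let $O(\tau)\subset S(\tau)$ be the union of the open simplices of the barycentric subdivision having a vertex in $\tau$. This is a contractible open subset of $L$, and it increases with $\tau$.

Define the *type* of a simplex $\sigma$ of $K$ to be the class of the map $\sigma\to S(f_0\sigma)$ under order-preserving isomorphisms. As $K$, $L$ and $f_0$ vary, only finitely many types occur. The type of a simplex determines those of its faces.

By induction on dimension, choose for each type a PL map $\sigma\times[0,1]\to O(f_0\sigma)$ which equals $f_0$ on $\sigma\times\{0\}$, agrees with the previous choices on $\partial\sigma\times[0,1]$, and has finite fibers on $\sigma\times\{1\}$. This is possible because $O(f_0\sigma)$ is a contractible $n$-manifold: extend over $\sigma\times\{1\}$, apply general position relative to its boundary, and fill in the prism. Order-preserving isomorphisms are unique, so these choices fit together on every $K$.

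Finally, for each $n$-dimensional type, choose a subdivision on whose simplices the final map is injective, and take its $n$-simplices as tiles. The number of tiles in a simplex of $K$ is bounded in terms of $n$ and $v_0$, and hence so is the multiplicity. ∎

## 3 Lipschitz maps

We collect here the results needed for Theorem 3. In this section $N$ is a closed simply connected Riemannian $n$-manifold, and $m\colon\mathcal M\to\Omega^*(N)$ is its real minimal model, with a fixed set of generators. The manifold is *formal* if there is a homomorphism of differential graded algebras $\mathcal M\to(H^*(N;\mathbf R),0)$ inducing an isomorphism in cohomology.

The obstructions are given by the following results.

**Theorem 14** (Heikkilä–Pankka [HP]; Berdnikov–Guth–Manin [BGM]). *If $N$ is quasiregularly elliptic, or if $N$ is formal and elliptic, then the graded algebra $H^*(N;\mathbf R)$ embeds in $\Lambda^*\mathbf R^n$.*

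In the other direction, we use a special case of the shadowing principle.

**Theorem 15** (Manin [Ma, Theorem 4-1]). *There is a constant $C$, depending only on $N$ and its minimal model, with the following property. Let $X$ be a finite $n$-dimensional simplicial complex with its standard simplexwise metric. Let $\phi\colon\mathcal M\to\Omega^*(X)$ be a homomorphism which is homotopic to the one induced by a constant map, and which sends the generators to forms of uniform norm at most $1$.*

*Then there are a $C$-Lipschitz map $g\colon X\to N$ and a homomorphism $\Phi\colon\mathcal M\to\Omega^*(X\times[0,1])$ which restricts to $g^*m$ and $\phi$ at the two ends, and which sends the generators of degree at most $n$ to forms of uniform norm at most $C$.*

By an *integral cube* of side $\ell\in\mathbf N$ we mean a translate of $[0,\ell]^n$ by an element of $\mathbf Z^n$. The *standard triangulation* of $\mathbf R^n$ divides each unit integral cube into $n!$ simplices, according to the order of the coordinates. It has valence $(n+1)!$.

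**Lemma 16.** *Suppose that $N$ is formal and that $H^*(N;\mathbf R)$ embeds in $\Lambda^*\mathbf R^n$. Then there are a Lipschitz map $F\colon\mathbf R^n\to N$ and a constant $c>0$ such that*
$$\int_QF^*\mathrm{vol}=c\,\ell^n+O(\ell^{n-1}), \tag{3}$$
*uniformly over all integral cubes $Q$ of side $\ell$.*

*Proof.* Regard $\Lambda^*\mathbf R^n$ as the algebra of constant forms, and let $\phi$ be the composite $\mathcal M\to H^*(N;\mathbf R)\to\Lambda^*\mathbf R^n$. Choose a closed element $a\in\mathcal M$ with $m(a)=\mathrm{vol}+d\beta$ for some form $\beta$ on $N$. Then $\phi(a)=c\,dx_1\wedge\dots\wedge dx_n$ with $c\ne0$. After a linear change of variables, $c$ is positive and the images of the generators are as small as we like.

Apply Theorem 15 to $X=[-R,R]^n$, $R\in\mathbf N$, with the standard triangulation. Its simplexwise metric is bi-Lipschitz to the Euclidean one, uniformly in $R$. The homotopy hypothesis holds because $X$ is contractible. We obtain uniformly Lipschitz maps $g_R$ and homomorphisms $\Phi_R$.

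The form $\Phi_R(a)$ is closed. It is bounded independently of $R$, since $a$ is a polynomial in generators of degree at most $n$. Apply Stokes' formula to $\Phi_R(a)$ on $Q\times[0,1]$ and to $g_R^*\beta$ on $Q$. This gives (3) for $g_R$ and all integral cubes $Q\subset X$, with an error term independent of $R$.

A subsequence of the $g_R$ converges locally uniformly to a Lipschitz map $F$. Integrals of Jacobians pass to the limit under uniform convergence with bounded Lipschitz constants, so $F$ satisfies (3). ∎

## 4 Proof of the deformation theorem

Propositions 11 and 8 together give the following relative statement, from which all our results are derived.

**Theorem 17.** *Let $f\colon W\to N$ be a $\pi_1$-surjective PL map with a tiling of multiplicity at most $v$ in which at most $b$ tiles meet $\partial W$. If $f$ has degree at least $4^n(v+b)$, then it is homotopic relative to $\partial W$ to a positive map.*

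*Proof of Theorem 1.* Every closed smooth $n$-manifold has a smooth triangulation of valence at most a constant $v_1(n)$. This follows from Whitney's construction [Wh, Chapter IV], applied to an embedding in $\mathbf R^{2n+1}$: the complex it produces is isomorphic to a subcomplex of the second barycentric subdivision of a cubical grid.

Triangulate the source and the target in this way. The edgewise subdivisions of the source [EG] have arbitrarily small mesh. On each simplex they are modeled on the standard triangulation of $\mathbf R^n$, so their valence is at most $v_0=(n+1)!\,v_1(n)$.

The given map has a simplicial approximation on one of these subdivisions. By Lemma 13, it is therefore homotopic to a map with a tiling of multiplicity at most $v$, where $v$ depends only on $n$. Theorem 17, with $b=0$, shows that $d(n)=4^nv$ has the required property. ∎

**Remark 18.** Smoothness was used only to bound the valence. For arbitrary closed PL manifolds $M$ and $N$, the same proof gives a threshold depending on the valences of their triangulations, but not on the map.

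*Proof of Theorem 3.* Condition (4) clearly implies (1) and (2). Each of these implies (3), by Theorem 14. So assume (3), and let $F$ be the map given by Lemma 16.

Fix a smooth triangulation of $N$. Since $F$ is Lipschitz, it has a simplicial approximation $f_0$ on the standard triangulation scaled by $1/s$, for some large integer $s$. The linear homotopy from $F$ to $f_0$ is Lipschitz. Order the vertices of $\mathbf R^n$ lexicographically, and apply Lemma 13 to obtain a map $f$ with a tiling of multiplicity at most $v$.

Since $N$ has finitely many simplices, only finitely many restrictions of $f_0$ to a simplex occur, up to translation. The same is then true of $f$, of its tiles, and of the homotopy from $f_0$ to $f$. In particular, this homotopy is Lipschitz. By Stokes' formula, $f$ also satisfies the estimate of Lemma 16.

Let $Q$ be an integral cube of side $\ell$. We have
$$\int_N\deg(f|_Q,y)\,\mathrm{vol}=\int_Qf^*\mathrm{vol}=c\,\ell^n+O(\ell^{n-1}).$$
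To turn this average into a pointwise bound, choose one subdivision of $N$ for which all the finitely many local models of $f$ become simplicial after subdividing their sources. The function $\deg(f|_Q,\cdot)$ is constant on each open $n$-simplex. Across a face, it changes by at most the number of preimages in $\partial Q$ of an interior point of that face, which is $O(\ell^{n-1})$. The subdivision does not depend on $Q$, so
$$\deg(f|_Q,y)=\frac{c\,\ell^n}{\mathrm{vol}(N)}+O(\ell^{n-1})$$
uniformly in $Q$ and in $y\notin f(\partial Q)$.

On the other hand, the number $b$ of tiles of $Q$ meeting $\partial Q$ is $O(\ell^{n-1})$. We can therefore fix $\ell$ so large that $f|_Q$ has degree at least $4^n(v+b)$ for every integral cube of side $\ell$. Since $N$ is simply connected, Theorem 17 provides a positive map $Q\to N$ that agrees with $f$ on $\partial Q$.

Divide $\mathbf R^n$ into the cubes of the lattice $\ell\mathbf Z^n$. Up to translation, only finitely many maps $f|_Q$ occur. Choose one positive replacement for each of them. The replacements agree on common faces, and so define a map $G\colon\mathbf R^n\to N$.

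The map $G$ is assembled from translates of finitely many orientation-preserving smooth embeddings of closed simplices. It is therefore Lipschitz, and its Jacobian is bounded below by a positive constant. This proves (4). ∎

**Remark 19.** In the proof that (3) implies (4), formality was used only through Lemma 16. Thus any closed simply connected manifold that receives a Lipschitz map satisfying the estimate of that lemma is quasiregularly elliptic.

*Proof of Corollary 4.* For $m\geq2$, closed $(m-1)$-connected manifolds of dimension at most $4m-2$ are formal [Mi]. For the first two assertions it therefore suffices to test condition (3) of Theorem 3.

Let $N$ be a closed simply connected five-manifold. Since $H^4(N;\mathbf R)=0$, an embedding sends $H^2$ to a space of two-forms all of whose products vanish. These forms are decomposable, and the corresponding planes meet pairwise non-trivially. Such planes either contain a common line or lie in a common three-space. Hence $b_2\le4$.

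Conversely, if $b_2\le4$, send a basis of $H^2$ to distinct forms $e_1\wedge e_i$. Send the Poincaré dual basis of $H^3$ to their Hodge duals, and the fundamental class to the volume form. This is an embedding of algebras.

For $\#^k(S^m\times S^m)$, an embedding requires $2k\le\binom{2m}{m}$, by comparing dimensions in degree $m$. If this inequality holds, choose $k$ distinct pairs $\{I,I^c\}$ of complementary $m$-element subsets of $\{1,\dots,2m\}$. Sending the two generators of each summand to $e_I$ and its Hodge dual gives an embedding.

On a compact symmetric space, the harmonic forms are parallel and form a subalgebra. The space is thus formal, and evaluation at a point embeds its cohomology in $\Lambda^*\mathbf R^n$. Theorem 3 applies if $n\ge4$. In lower dimensions the space is a sphere, for which the result is classical. ∎
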